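\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Sbb}{\mathbb{S}^2}
\newcommand{\EBHS}{E_{\mathrm{BHS}}}
\newcommand{\CBHS}{C_{\mathrm{BHS}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hh}{\mathcal{H}^1}
\newcommand{\Pl}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cost}{cost}

\title{The $\sqrt N$ Term in Smale's Seventh Problem\\ and a Polynomial-Time Construction That Attains It}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
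Smale's seventh problem is to compute, in polynomial time, $N$ points on $\Sbb$ whose logarithmic energy exceeds the minimum $E_{\min}(N)$ by $O(\log N)$. The first three terms of the minimum are now known to be the Brauchart--Hardin--Saff expansion $\EBHS(N)$. We prove that there is a fourth:
\[
E_{\min}(N)=\EBHS(N)+C_*\sqrt N+o(\sqrt N),\qquad C_*>0 .
\]
The constant $C_*$ is the value of a variational problem for networks of grain boundaries on the sphere.

We also give a deterministic algorithm that uses polynomially many bit operations and comes within $o(\sqrt N)$ of the true minimum, so that it reproduces all four terms. The best earlier polynomial-time gap was of order $N^{2/3}$, and its proof assumed a locality hypothesis. Our construction repeats short pieces of grain boundary along a fixed network and fills the rest of the sphere with a dislocated triangular lattice. The only recent result that the proofs use is the existence of sharp Fourier minorants for planar Gaussians.
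\end{abstract}

\section{Introduction}

The logarithmic energy of $X_N=\{x_1,\dots,x_N\}\subset\Sbb$ is
\[
E(X_N)=\sum_{i<j}\log\frac1{|x_i-x_j|},
\]
and $E_{\min}(N)$ denotes its least value. The seventh problem on Smale's list~\cite{Smale} is to find $X_N$ with $E(X_N)-E_{\min}(N)=O(\log N)$ in time polynomial in $N$. Progress depends on understanding the minimum, of which three terms are known:
\[
\EBHS(N)=\tfrac12\bigl(\tfrac12-\log2\bigr)N^2-\tfrac14N\log N+\tfrac12\CBHS N,\qquad
\CBHS=2\log2+\tfrac12\log\tfrac23+3\log\tfrac{\sqrt\pi}{\Gamma(1/3)} .
\]
B\'etermin and Sandier~\cite{BS} showed that a linear term exists. Its value was conjectured by Brauchart, Hardin, and Saff~\cite{BHS} and established in 2026 by OpenAI~\cite{OA1,OA2}. Thus $E_{\min}=\EBHS+o(N)$, and the next term was conjectured to be of order $\log N$~\cite{BHS}. On the algorithmic side, Smale's accuracy can be reached in exponential time~\cite{Bel}. Kabra et al.~\cite{TZ} recently gave a linear-time construction whose energy, under a locality hypothesis, is $\EBHS(N)+\Theta(N^{2/3})$.

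\subsection{Why Existing Methods Miss the $\sqrt N$ Term}

Continuum elasticity predicts that curvature forces about $\sqrt N$ defects into a spherical crystal, arranged along grain boundaries~\cite{BNT}. Each costs an amount of order one, which depends on the positions of the individual points around it. Accuracy $o(\sqrt N)$ therefore requires both an optimal network of boundaries and an optimal microscopic structure along it. Three lines of earlier work bear on this.
\begin{enumerate}[label=\textbf{\arabic*.}]
\item \textbf{Explicit constructions.} The terraced rings of~\cite{TZ}, and the hexagonal patches used by Steinerberger~\cite{St} for a Riesz energy, prescribe their defects in advance. No optimal grain boundary is known explicitly, so this approach has no candidate at order $\sqrt N$.
\item \textbf{Lower bounds.} Fourier certificates~\cite{OA1} and Voronoi calibrations~\cite{OA2,MS} are sharp for the perfect lattice. Their stability versions~\cite{MS}, \cite[Appendix~B]{Abr} bound the number of defects but do not give their exact cost.
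\item \textbf{Polycrystal limits.} For a planar continuum model, Lauteri and Luckhaus~\cite{LL} proved the Read--Shockley law~\cite{RS}, by which a boundary of small angle $\theta$ costs about $\theta\log(1/\theta)$ per unit length. Fortuna, Garroni, and Spadaro~\cite{FGS} found the $\Gamma$-limit of that model. Limits for rigid short-range particle models appear in~\cite{FKS,KZ}. These are the closest precedents for our method. They involve neither curvature nor long-range forces.
\end{enumerate}

\subsection{Resolution via Copied Walls}

We never identify an optimal grain boundary. Instead we show that a minimizer with many points is a polycrystal whose energy is carried, up to a small fraction, by nearly straight boundaries, which we call \emph{walls}. For every much larger $N$, we redraw the same network and lay copies of one short piece of each wall end to end. This transfers the value of $(E_{\min}-\EBHS)/\sqrt N$ from a subsequence to all large $N$, using a finite amount of data. There are three obstacles.
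\begin{itemize}
\item \textbf{Locality.} The discarded part of the minimizer must not have negative energy. We deduce this from the Gaussian certificates of~\cite{OA1} (Proposition~\ref{p:pos}).
\item \textbf{Curvature.} Flattening a macroscopic piece of the sphere costs order $N$, so walls must be found in mesoscopic patches. Most such patches carry very little energy, and we need a Read--Shockley bound that is uniform over them (Proposition~\ref{p:rs}).
\item \textbf{Neutrality.} A crystal patch of size $\rho$ glued in naively has a charge of order $\rho$, which is far too expensive. We cancel it with a pair of dislocations, at cost $O(\log\rho)$ (Lemma~\ref{l:patch}).
\end{itemize}

\subsection{Main Results}
\begin{enumerate}[label=(\roman*)]
\item \textbf{The fourth term (Theorem~\ref{t:main}).} The ratio $(E_{\min}(N)-\EBHS(N))/\sqrt N$ converges to a constant $C_*\in(0,\infty)$, given by the variational formula~\eqref{e:cost}. In particular, the conjectured $O(\log N)$ remainder is false.
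\item \textbf{Polynomial time, gap $o(\sqrt N)$ (Corollary~\ref{c:alg}).} One deterministic Turing machine outputs, in time polynomial in $N$, rational points $X_N\subset\Sbb$ with $E(X_N)-E_{\min}(N)=o(\sqrt N)$.
\end{enumerate}
Both results use the computer-assisted theorem of the preprint~\cite{OA1}, quoted below as Theorem~\ref{t:oa}. We do not reach Smale's $O(\log N)$.

\section{The \texttt{Polycrystal} Algorithm}\label{s:alg}

We work on the sphere $S_R$ of radius $R=\sqrt{N/4\pi}$, where the points have density one. Let $\Lambda$ be the planar triangular lattice of density one, with spacing $a=(4/3)^{1/4}$. The symbol $\lesssim$ hides an absolute constant, and $c,C$ denote small and large constants. Put $\psi(x)=x\log(2+1/x)$. This function is increasing and subadditive, and $\psi(x)/x$ is decreasing.

\subsection{States, Walls, and Plans}\label{s:def}

\paragraph{States.} Following Sandier and Serfaty~\cite{SS}, we record an electric field along with the points. Fix an explicit smooth radial bump $\phi\ge0$ of integral $1$, supported in radius $1/100$. A \emph{state} on a region of the plane or of $S_R$ is a pair $(X,F)$, where $X$ is a $\frac1{10}$-separated set and $F$ is a continuous vector field with locally bounded divergence. Its \emph{residual} is
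\[
q=\sum_{x\in X}\phi(|\cdot-x|)-1-\dv F ,
\]
and the state is \emph{neutral} if $q=0$. On $S_R$ we use chordal distance in $\phi$, so each bump has mass $1$ and a neutral state has exactly $N$ points. Every rigid copy $\Lambda'$ of $\Lambda$ has a periodic gradient field $F_{\Lambda'}$ that makes it neutral. With $c_0$ the mean of $|F_\Lambda|^2$, the \emph{energy density} is
\[
e=\pi(|F|^2-c_0).
\]

\paragraph{Defect and orientation.} Draw a copy $\Lambda'$ in Lambert's equal-area chart centered at $x$. Let $d$ be the least number such that each point of $X$ or $\Lambda'$ in $B(x,5)$ is within $d$ of the other set, truncated at $1$. Define
\[
D_0(x)=\min_{\Lambda'}d^2,\qquad D(x)=\min_{\Lambda'}\Bigl(d^2+\sup_{B(x,5)}|F-F_{\Lambda'}|^2\Bigr).
\]
Chaining overlapping discs shows that on $B(x,L)$, $L\ge2$, the state is within
\begin{equation}\label{e:chain}
CL^C\Bigl(\Bigl(\int_{B(x,L+C)}D\Bigr)^{1/2}+R^{-2}\Bigr)
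\end{equation}
of a single perfect lattice. For the points alone, $D_0$ may replace $D$. In the plane we read $R=\infty$.

A lattice with a bond in direction $\theta$ has \emph{orientation} $e^{6i\theta}$. Let $A(x)$ be the orientation of a measurably chosen minimizer in $D_0(x)$. On the sphere, orientations are unit vectors in the sixth power of the tangent line bundle, and derivatives are covariant. A \emph{radial field} on a disc or cell is an orientation transported along geodesics from its center. At distance $r$ from the center its derivative is $O(r/R^2)$.

\paragraph{Pull-backs.} By Bogovski\u{\i}'s explicit formula, a bounded function $f$ of mean zero on a disc equals $\dv G$, where $G$ is continuous, supported in the disc, and
\begin{equation}\label{e:bog}
|G(x)|\lesssim\int|f(y)|\,|x-y|^{-1}dy .
\end{equation}
Let $u$ be a map that is $\eps$-close in $C^2$ to an isometry on each unit disc. To \emph{pull back} a neutral state with bounded field, take the points $u^{-1}(X)$ and pull back the flux form of $F$. Each distorted bump still has mass $1$, and we make it round using~\eqref{e:bog}. The field changes by $O(\eps)$, and the new residual is $\operatorname{Jac}u-1$. In particular, a spherical disc of radius $t\lesssim R^{3/5}$ can be \emph{flattened} through Lambert's chart, with $\eps\lesssim t^2/R^2$. This preserves neutrality, changes integrals of $e$ against bounded weights by $O(t^{2/3})$, and changes $\int D$ by at most a constant factor plus $o(1)$.

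\paragraph{Limits and walls.} Let $C_0$ be the constant of Lemma~\ref{l:field}. Consider neutral planar states on dilates $t_j\Omega$ of an open set, with $t_j\to\infty$, such that
\begin{equation}\label{e:seq}
X_j\text{ is $\tfrac12$-separated},\qquad |F_j|\le C_0,\qquad \textstyle\int D_j=O(t_j).
\end{equation}
Their \emph{limit} is $(A,m,\lambda)$ if $A_j(t_j\cdot)\to A$ in $L^1_{\rm loc}$, while $t_jD_j(t_j\cdot)\to m$ and $t_je_j(t_j\cdot)\to\lambda$ as distributions. A \emph{wall limit} of type $(A^+,A^-)$ and cost $s$ is a limit on $(-2,2)^2$ in which $A=A^\pm$ is constant above and below the horizontal axis, $m$ is a multiple of length on the axis, and $\lambda$ is $s$ times length on the axis. The \emph{wall tension} $\sigma(A^+,A^-)$ is the infimum of $\max(s,0)$ over such limits. For a wall in another direction, orientations are measured relative to the wall.

\paragraph{Plans.} A \emph{plan} $\Pl$ consists of a finite geodesic triangulation of $\Sbb$, an orientation field $A$ that is $C^1$ on each closed triangle, and finitely many disjoint closed segments $\Gamma_i$, the \emph{walls}. Each wall lies inside an edge, and the one-sided values $A_i^\pm$ are parallel along it. Put $\len=\sum|\Gamma_i|$, and let $\var$ be the total variation of $A$ off the walls, jumps included. For $1/\delta\in\{2,3,\dots\}$ define
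\begin{equation}\label{e:cost}
\begin{gathered}
\cost(\Pl,\delta)=\sum_i\sigma(A_i^+,A_i^-)\,|\Gamma_i|+C_1\bigl(\var+\sqrt\delta+\delta\len\bigr)\log\frac1\delta,\\
C_*=\frac1{\sqrt{4\pi}}\inf_{\Pl,\delta}\cost(\Pl,\delta).
\end{gathered}
\end{equation}
Here $C_1$ is any sufficiently large absolute constant. Theorem~\ref{t:main} shows that $C_*$ does not depend on it.

\paragraph{Tiles.} For each wall, take a wall limit of nearly optimal cost and one state from its sequence, at a large scale $L=t_j$. The \emph{tile} is this state on $[-L,L]\times[-h,h]$, where $\eta L\le h\le2\eta L$ and $\eta$ is small. A point on a long side, at distance at least $C/\delta$ from the corners, is \emph{clean} if on the disc of radius $C/\delta$ around it the state is within a tolerance $\eps_1$ of a perfect lattice whose orientation is within $\delta$ of $A_i^\pm$. All other boundary points are \emph{unclean}. The limit $m$ vanishes off the axis and $A$ is constant on each side. So, by~\eqref{e:chain} and Fubini's theorem, we can choose $h$ so that the unclean length is at most $4h+o(L)$.

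The plan, $\delta$, and the tiles are fixed data, independent of $N$. Given $N$, we dilate the plan to $S_R$. Along each wall we lay as many copies of its tile as fit, with gaps of width $10$, using cylindrical equal-area coordinates around the wall. The rectangle spanned by this row is the wall's \emph{band}.

\subsection{Stage 1: Orientations and Mesh}

A \emph{cell of level $k$} is the central projection of a dyadic square of side $2^{-k}$ on a face of a cube. Choose $k_0$ and $J$ with $4^{-k_0}\asymp\delta$ and $2^{-J}R\asymp\tau:=R^{2/3}$.
\begin{enumerate}[label=\textbf{\arabic*.}]
\item \textbf{Reference field.} Put any orientation at the center of each cell of level $k_0$. Transport it from centers of cells to centers of their children down to level $J$, and extend it radially in each cell of level $J$. Call the result $\omega$. (This is the dyadic scheme of branched transport~\cite{Xia}, applied to curvature.)
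\item \textbf{Rounding.} On each cell of level $J$ let $A^\sharp=\omega e^{i(\vartheta+2\pi\delta j)}$, with $j\in\mathbb Z$ chosen to be closest to $A$ at the center. On cells within distance $\tau$ of a wall use instead $A_i^\pm$, transported perpendicularly from the wall's great circle.
\item \textbf{Seams.} The \emph{seams} are the sides of the cells of level $J$, together with the $O(1)$ pieces of those great circles, of length $O(\tau)$, across which $A^\sharp$ jumps outside the bands. Let $\delta_\gamma$ be the largest jump of $A^\sharp$ across the seam $\gamma$. Choose the common offset $\vartheta\in[0,2\pi\delta)$, from a grid of mesh $N^{-2}$, to minimize $\sum|\gamma|\psi(\delta_\gamma)$.
\item \textbf{Mesh.} With a large constant $\rho_0$, put
\begin{equation}\label{e:rho}
\rho(x)=\max\Bigl\{\rho_0,\ c\min\Bigl(\tau,\ \delta^{-1}+\dist(x,\text{bands}),\ \min_\gamma\bigl(\delta_\gamma^{-1}+\dist(x,\gamma)\bigr)\Bigr)\Bigr\}.
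\end{equation}
The \emph{mesh} is the Delaunay triangulation of a maximal set in which $|p-p'|\ge\min(\rho(p),\rho(p'))$. Since $\rho$ is $c$-Lipschitz, each face $T$ has angles $\gtrsim1$ and diameter comparable to $\rho_T:=\min_T\rho$.
\end{enumerate}

\subsection{Stages 2--3: Points and Neutrality}

Each vertex $p$ of the mesh receives a lattice $u_p^{-1}(\Lambda)$, where $u_p$ is Lambert's chart at $p$ followed by a rigid motion. A vertex within a few mesh lengths of a clean point receives that point's lattice. Any other vertex receives a lattice of orientation $A^\sharp(p)$. A face is \emph{matched} if the orientations of its three lattices differ by at most $C/\rho_T$, for a constant $C$ fixed before $\rho_0$.

\begin{lemma}[Joining Lattices]\label{l:patch}
There is an explicit state on $S_R$ with $|F|,|q|\lesssim1$ such that
\[
\int_TD\lesssim\log\rho_T,\qquad\int_T|q|\lesssim1
\]
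for each face $T$ that touches only matched faces. If moreover $\rho_T\lesssim1/\delta$ and the three lattices of $T$ agree up to a small $\eps_1$, then the state agrees with them on $T$ up to $O_\delta(\eps_1+R^{-2})$.
\end{lemma}

\textbf{Stage 2} builds this state and pastes the tiles over it. The two fields are blended by a cutoff $\zeta$ of unit width along each tile boundary. We keep the tile's points within distance $1$ of $\{\zeta>0\}$, and those other points within distance $1$ of $\{\zeta<1\}$ that are at least $1/4$ away from the former. \textbf{Stage 3} applies the next lemma to the family $\mathcal T$ of faces that meet the $10$-neighborhood of the complement of the tiles. The output is the resulting point set, scaled back to $\Sbb$.

\begin{lemma}[Restoring Neutrality]\label{l:repair}
Suppose that $|F|,|q|\lesssim1$ and that $q$ is supported on an edge-connected family $\mathcal T$ of faces. The state can be made neutral by explicit changes within distance $O(\rho_T)$ of the faces $T\in\mathcal T$, so that $D_{\rm new}\le2D+f$ with
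\[
\int f\lesssim\sum_{T\in\mathcal T}\Bigl(1+\int_T|q|\Bigr)^2\log\rho_T .
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{a:alg}.

\section{Complexity Analysis}

\begin{proposition}[Complexity]\label{p:time}
There is an absolute constant $C_2$ with the following property. After an arbitrarily small perturbation of the fixed data, a Turing machine carries out Stages~1--3 in at most $N^{C_2}$ steps for all large $N$. It outputs rational points of $\Sbb$, and rounding changes the energy by $O(1)$.
\end{proposition}

\begin{proof}
Approximate the vertices and wall ends of the plan by rational points, and the angle of $A$ on each triangle, in $C^1$, by a rational polynomial. The analysis in Appendix~\ref{a:upper} needs only that $A$ is within $O(\delta)$ of $A_i^\pm$ beside each wall, so it is unaffected. The field of a tile is the sum of the radial fields of its bumps, the field $-x/2$, and a continuous divergence-free field. Move the points to rational positions and approximate the last term uniformly by the curl of a rational polynomial. The tile stays neutral. Finitely many rational lattices serve all its clean points, with tolerance $2\eps_1$. The data are now finite.

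Stage~1 involves polynomially many cells and offsets, a greedy selection from a fine grid, and a convex hull. The maps and fields of Stage~2 are built from explicit functions by a bounded number of nested integrations and differentiations, with polynomially bounded derivatives. Riemann sums and difference quotients therefore give them, and the numbers $\int_Tq$, to accuracy $N^{-10}$ in polynomial time. The points solve $u(x)\in\Lambda$ for maps $u$ that are locally close to isometries. They are found by fixed-point iteration from a fine grid, with duplicates removed. Stage~3 needs a spanning tree and a greedy insertion of points.

Each comparison with a threshold may be decided either way within an error $N^{-5}$ without affecting the estimates. The data enter the running time only through constant factors. Finally, the points are separated, so moving each by $O(N^{-5})$ to a rational point changes $E$ by $O(1)$.
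\end{proof}

\section{Accuracy Analysis}

This section states the steps and deduces the main results from them. The remaining proofs are in Appendices~\ref{a:alg} and~\ref{a:acc}.

\subsection{The Energy Is Local}

\begin{lemma}[Field Formula]\label{l:field}
If $X\subset S_R$ is a $\frac1{10}$-separated set of $N$ points, then
\[
E(X/R)-\EBHS(N)=\min_F\int e+O(1),
\]
where the minimum over neutral states $(X,F)$ is attained at the gradient field. If $X/R$ minimizes $E$, then $X$ is $\pi^{-1/2}$-separated, its covering radius is $O(1)$, and its gradient field satisfies $|F|\le C_0/2$ for an absolute constant $C_0$.
\end{lemma}

\begin{lemma}[Energy Is Carried by Defects]\label{l:local}
Write $f^*(x)=\sup_{B(x,C)}|f|$. For a neutral state and a $C^2$ weight $w$ supported away from the boundary of its region,
\[
\Bigl|\int we\Bigr|\lesssim\int\Bigl(w^*(D+R^{-2})+|\nabla w|^*\sqrt D+|\nabla^2w|^*\Bigr).
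\]
\end{lemma}

Let $k_\alpha(x)=e^{-\pi\alpha|x|^2}$, let $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, and let $\Lambda^*$ be the dual lattice.

\begin{theorem}[Sharp Gaussian Minorants; OpenAI~\cite{OA1}]\label{t:oa}
For each $\alpha>0$ there is a real radial Schwartz function $f_\alpha$ on $\mathbb R^2$ with $f_\alpha\le k_\alpha$ and $\widehat f_\alpha\ge0$, such that $f_\alpha=k_\alpha$ on $\Lambda\setminus\{0\}$ and $\widehat f_\alpha=0$ on $\Lambda^*\setminus\{0\}$.
\end{theorem}

We use only this statement. In particular, we need no uniformity in $\alpha$ and no strictness.

\begin{proposition}[Local Positivity and Coercivity]\label{p:pos}
Consider minimizers with their gradient fields, along a sequence $N\to\infty$. Put $M=\int D$ and $t=R^{3/5}$.
\begin{enumerate}[label=(\roman*),nosep]
\item If $w=w_N\ge0$ and $|\nabla^kw|=O(t^{-k})$ for $k=0,1,2$, then $\int we\ge-o(M+R)$.
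\item If $\liminf M/R>0$, then $\liminf M^{-1}\int e>0$.
\end{enumerate}
\end{proposition}

\subsection{The Orientation Changes Only Across Walls}

For a planar disc $B$ of radius $\ell$, put $\osc(B)=\ell^{-1}\min_{|z|=1}\int_B|A-z|$. The following is a particle version of the lower bound of Lauteri and Luckhaus~\cite{LL}. It needs no boundary condition and allows disclinations.

\begin{proposition}[Read--Shockley Bound]\label{p:rs}
For a planar state, a disc $B$ of radius $\ell\ge C$, and any $K\ge1$,
\[
\osc(B)\lesssim K+\frac{M_B}K+\frac{e^{CK}(1+M_B)^2}\ell,\qquad M_B=\int_{10B}D .
\]
\end{proposition}

\begin{lemma}[Structure of Limits]\label{l:limit}
Every sequence satisfying~\eqref{e:seq} has a subsequence with a limit $(A,m,\lambda)$. The convergence to $\lambda$ is locally in the dual norm of $C^2$, and $|\lambda|\lesssim m$. The field $A$ lies in $BV_{\rm loc}$, its derivative is concentrated on its jump set $J_A$, and
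\[
m\gtrsim\psi(|A^+-A^-|)\,\Hh|_{J_A}.
\]
At $\Hh$-almost every point of $J_A$, the density $s$ of $\lambda$ with respect to $\Hh|_{J_A}$ satisfies $\max(s,0)\ge\sigma(A^+,A^-)$.
\end{lemma}

\subsection{The $\sqrt N$ Term}

\begin{proposition}[Every Plan Can Be Built]\label{p:upper}
Given $\Pl$ and $\delta$ with finite cost, and $\eps>0$, the tiles can be chosen so that the output of \texttt{Polycrystal} satisfies $E(X_N)-\EBHS(N)\le(\cost(\Pl,\delta)+\eps)R$ for all large $N$.
\end{proposition}

\begin{proposition}[Minimizers Yield Plans]\label{p:lower}
The number $\underline c=\liminf_{N\to\infty}(E_{\min}(N)-\EBHS(N))/R$ is positive, and $\inf_{\Pl,\delta}\cost(\Pl,\delta)\le\underline c$.
\end{proposition}

\begin{theorem}[The Fourth Term of the Minimal Energy]\label{t:main}
The constant $C_*$ of~\eqref{e:cost} is positive and finite, and
\[
E_{\min}(N)=\tfrac12\bigl(\tfrac12-\log2\bigr)N^2-\tfrac14N\log N+\tfrac12\CBHS N+C_*\sqrt N+o(\sqrt N).
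\]
\end{theorem}

\begin{proof}
A plan without walls has finite cost. By Propositions~\ref{p:upper} and~\ref{p:lower},
\[
\limsup\frac{E_{\min}-\EBHS}R\le\inf\cost\le\underline c,\qquad \underline c>0 .
\]
Now substitute $R=\sqrt{N/4\pi}$.
\end{proof}

\begin{corollary}[Accuracy Relative to the Minimum]\label{c:alg}
There is a deterministic Turing machine that, in time polynomial in $N$, outputs $N$ distinct rational points of $\Sbb$ with $E(X_N)-E_{\min}(N)=o(\sqrt N)$.
\end{corollary}

\begin{proof}
We search over the finite data in the manner of Levin~\cite{Lev}. Run each of the first $N$ Turing machines on input $N$ for $N^{C_2}$ steps. Among the outputs that are lists of $N$ distinct rational points of $\Sbb$, and one default list, return one that maximizes the rational number $\prod_{i<j}|x_i-x_j|^2$. This takes polynomial time. For each $\eps>0$, Propositions~\ref{p:time} and~\ref{p:upper} provide a fixed machine that achieves $\EBHS(N)+(C_*+\eps)\sqrt N$ within the time limit for all large $N$. Theorem~\ref{t:main} completes the proof.
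\end{proof}

\section{Conclusion and Future Work}

The minimal logarithmic energy has a term $C_*\sqrt N$, equal to the least cost of a network of grain boundaries, and this term can be attained in polynomial time. Because the proof uses compactness, it gives neither a rate for the error $o(\sqrt N)$ nor the numerical value of $C_*$, and the algorithm is not a practical one. The next question on the way to Smale's accuracy is whether a gap $O(N^{1/2-c})$ is achievable in polynomial time. Along our route this would require near-optimal plans and tiles whose size grows as a power of $N$.

\appendix

\section{Proofs for the Algorithm}\label{a:alg}

\subsection{Proof of Lemma~\ref{l:patch}}

Work at one scale $\rho=\rho_T$. Call a vector field $v$ \emph{tame} if $\nabla^kv=O_k(\rho^{-k})$ and $\nabla^k\dv v=O_k(\rho^{-2-k})$ for all $k\ge0$. Since
\begin{equation}\label{e:det}
\det(I+\nabla v)=1+\dv v+\det\nabla v ,
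\end{equation}
the second condition says that $\mathrm{id}+v$ preserves area up to $O(\rho^{-2})$, with the corresponding bounds on derivatives. Such maps are therefore closed under composition. Lambert's charts deviate from isometries by $O(\rho^3/R^2)=O(1)$. Hence, for vertices $p,p'$ of a matched face, $u_{p'}\circ u_p^{-1}$ is such a map, once we compose it with the symmetry of $\Lambda$ that brings it closest to the identity.

\emph{Cutting off.} Let $v$ be tame on a disc of size $\rho$, or on an annulus of size $\rho$ through which its flux is $O(1)$. Radial integration gives a field of size $O(1/\rho)$ with the same divergence and flux. The difference is $\nabla^\perp S$ for a function $S=O(\rho)$. For a cutoff $\zeta$ at scale $\rho$, the field
\begin{equation}\label{e:cut}
\zeta v+S\nabla^\perp\zeta
\end{equation}
has divergence $\zeta\dv v+\nabla\zeta\cdot(v-\nabla^\perp S)$. It is thus tame, and it interpolates between $0$ and $v$.

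\emph{Edges.} We define a map $u$ to the plane, up to symmetries of $\Lambda$. Near a vertex $p$ put $u=u_p$. Along an edge $pp'$ of a matched face, pass from $u_p$ to $u_{p'}$ by~\eqref{e:cut}. This defines $u$ within distance $c\rho$ of these edges.

\emph{Faces.} On the resulting collar inside a matched face, $u=\mathrm{id}+v$ in the chart of one vertex. The field $v$ is tame but may increase by some $b\in\Lambda$, $|b|\lesssim1$, after one turn. Let $l_b$ be the linear function with $\nabla^\perp l_b=b$, and define the dislocation
\[
v_{b,z}(x)=\tfrac1{2\pi}\nabla^\perp\bigl(l_b(x-z)\arg(x-z)\bigr).
\]
It is divergence-free and increases by $b$ around $z$. It is constant on rays from $z$, so $\det\nabla v_{b,z}=0$.

With $z$ the center of the face, $v-v_{b,z}$ is single-valued on the collar and has flux $O(\rho)$. A dipole $v_{b',z'}-v_{b',z''}$ is also single-valued there and has flux $\pm l_{b'}(z'-z'')$. Take $b'\in\Lambda$ of large constant length, and $z',z''$ opposite each other on a circle of radius $c\rho$ around $z$. Rotating the pair, we can match the flux of $v-v_{b,z}$. Let $v_0$ be the sum of the three dislocations. If $b=0$ and the flux of $v$ is at most $1$ in absolute value, put $v_0=0$ instead. Cut off $v-v_0$ inside the collar by~\eqref{e:cut}, obtaining a tame field $v_1$, and set $u=\mathrm{id}+v_0+v_1$ on the face. With $r$ the distance to $\{z,z',z''\}$, \eqref{e:det} gives
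\[
|\nabla u-I|\lesssim r^{-1},\qquad|\nabla^2u|\lesssim r^{-2},\qquad|\operatorname{Jac}u-1|\lesssim(\rho r)^{-1}.
\]

\emph{The state.} Pull back $(\Lambda,F_\Lambda)$ by $u$. This is well defined because $F_\Lambda$ has the symmetries of $\Lambda$. Delete the points, and cut off the field over a unit distance, where $r\le C$ and on unmatched faces. On a face touching only matched faces, $D\lesssim(1+r)^{-2}$ and $|q|\lesssim(\rho r)^{-1}$ outside three discs of bounded radius. Integration gives the two bounds. If the lattices nearly agree, then $v_0=0$ and $v_1$ is small, because~\eqref{e:cut} is linear in $v$. \qed

\subsection{Proof of Lemma~\ref{l:repair}}

The total $\int q=|X|-N$ is an integer. Working inward from the leaves of a spanning tree of $\mathcal T$, transfer charges of size at most $1$ between adjacent faces so that the charge of each face becomes an integer $n_T=\int_Tq+O(1)$. Remove $n_T$ points from $T$, or add $-n_T$. By the divergence theorem, $T$ holds $|T|+\int_Tq+O(\rho_T)$ points. The new number is thus $|T|+O(\rho_T)\in[0,2|T|]$, so there are enough points to remove and enough room to add.

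The new residual is a sum of bounded functions $q_T$ of mean zero, each supported within $O(\rho_T)$ of $T$, with $\|q_T\|_1\lesssim1+\int_T|q|$. Add to $F$ the fields $G_T$ given by~\eqref{e:bog}. Their supports have bounded overlap, and
\[
\sup_{B(x,5)}|G_T|\lesssim\int\frac{|q_T(y)|}{1+|x-y|}\,dy+\Bigl(\int_{B(x,6)}|q_T|\Bigr)^{1/2}.
\]
The square of this integrates to $O((1+\|q_T\|_1)^2\log\rho_T)$ over a disc of radius $O(\rho_T)$. Each added or removed point contributes $O(1)$ more. \qed

\subsection{Proof of Proposition~\ref{p:upper}}\label{a:upper}

Put $Z=(\var+\sqrt\delta+\delta\len)\log(1/\delta)$.

\emph{Step 1: the seams.} Measure lengths on $\Sbb$ for the moment. Suppose two adjacent cells of level $J$ have their last common ancestor at level $k\ge k_0$. The jump of $\omega$ between them is the holonomy of a loop of length $O(2^{-k})$, so it is $O(4^{-k})$. If there is no such ancestor, the jump is $O(4^{-k_0})$ modulo $2\pi\delta$. So the sides fall into classes $k_0\le k\le J$ of total length $O(2^k)$, on which $\omega$ jumps by at most $d=C4^{-k}$ modulo $2\pi\delta$.

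Let $d'$ be the change in the angle of $A$ between the centers of two adjacent rounded cells. The jump of $A^\sharp$ is at most $d+2\pi\delta j$, where the integer $j\ge0$ has mean $O((d+d')/\delta)$ over the offset $\vartheta$. The mean of $\psi(\delta_\gamma)$ is therefore $\lesssim\psi(d)+d'\log(1/\delta)$. We have
\[
\sum_{k\ge k_0}2^k\psi(4^{-k})\lesssim\sqrt\delta\log(1/\delta),\qquad \sum2^{-J}d'\lesssim\var+o(1),
\]
the latter because $A$ is piecewise $C^1$. Between a rounded cell and a cell near a wall the jump is $O(\delta)$, with boundedly many exceptions. Returning to $S_R$, we obtain $\sum|\gamma|\psi(\delta_\gamma)\lesssim ZR+o(R)$.

\emph{Step 2: the mesh.} The sum of $\log\rho_T$ over a family of faces is comparable to the integral of $\rho^{-2}\log\rho$ over them. In~\eqref{e:rho}, a seam contributes $O(|\gamma|\psi(\delta_\gamma)+\log^2R)$ to this integral, and there are $O(R^{2/3})$ seams. The term $\tau$ contributes $O(R^{2/3}\log R)$. The exteriors and borders of the bands contribute $O(R\len\psi(\delta))+o(R)$. Apart from faces near the gaps, which are counted below,
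\[
\sum_{T\in\mathcal T}\log\rho_T\lesssim ZR+o(R).
\]

\emph{Step 3: the defect.} A face with $\rho_T\lesssim\rho_0$ contributes $O(1)$ to $\int D$ and to the bound of Lemma~\ref{l:repair}. A larger face meets boundedly many seams, each with $\delta_\gamma\lesssim1/\rho_T$. Between seams $|\nabla A^\sharp|\lesssim\tau/R^2\le\rho_T^{-2}$. The lattices taken from clean points deviate from $A^\sharp$ by $O(\delta)$, and $\rho\lesssim1/\delta$ there. Hence such a face is matched unless it crosses a wall inside a band. For faces in or next to $\mathcal T$, that happens only near the short sides of the tiles.

Where all nearby boundary points are clean, the two pasted states agree up to $O_\delta(\eps_1+R^{-2})$. We fix $\eps_1$ so small that the bounds of Lemma~\ref{l:patch} survive the pasting there. The remaining faces lie within $O(1/\delta)$ of unclean points. They number $O_\delta(\eta L)+o(L)$ per tile and cost $O_\delta(1)$ each.

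Call $[-L+2h,L-2h]\times[-h/3,h/3]$ the \emph{core} of a tile. The tile's own defect outside its core, or within distance $C$ of the core's boundary, is $O(\eta L)+o(L)$, with a constant depending on the wall limit. By Lemmas~\ref{l:patch} and~\ref{l:repair}, the defect of the final state in these regions and outside the tiles is at most
\[
CZR+\bigl(O(\eta)+o_L(1)\bigr)R+o(R).
\]
Here $C$ is absolute, $O(\eta)$ depends on $\Pl$, $\delta$ and the wall limits, and $o_L(1)\to0$ as $L\to\infty$.

\emph{Step 4: the energy.} Let $w$ be a sum of cutoffs at scale $h$, one for each tile, equal to $1$ on the core and supported at distance $h/2$ from the tile's boundary. For $h\gg1/\delta$, Stages~2 and~3 leave the tile unchanged on the support of $w$. If the chosen wall limits have costs $s_i$, then
\[
\int we\le R\sum_i\bigl(\max(s_i,0)+o_L(1)\bigr)|\Gamma_i|+o(R).
\]
Apply Lemma~\ref{l:local} to $1-w$, using $|\nabla w|\sqrt D\le|\nabla w|^2+D$. It bounds $\int(1-w)e$ by a constant times the defect of Step~3, plus $O(1/\eta)$ per tile. Choose the $s_i$ nearly optimal, then $\eta$ small, then $L$ large, and apply Lemma~\ref{l:field}. \qed

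\section{Proofs for the Accuracy Analysis}\label{a:acc}

\subsection{Proof of Lemma~\ref{l:field}}

Among fields of divergence $\nu$, the gradient has the least $L^2$ norm, and for it $2\pi\int|F|^2=-\iint\log|x-y|\,\nu(x)\nu(y)$. A bump and a point charge have the same potential outside the bump, up to a constant that is immaterial by neutrality. So replacing bumps by points and dropping the diagonal changes the double integral by $N(c_\phi+O(R^{-2}))$, where $c_\phi$ is the corresponding planar constant. The result is $2E(X/R)-(\frac12-\log2)N^2+N\log R$. The same replacement for $\Lambda$ shows that $2\pi c_0+c_\phi$ is its renormalized energy per point, which equals $\CBHS-\frac12\log4\pi$~\cite{BS}. This proves the formula.

The separation of minimizers is Dragnev's bound $2/\sqrt{N-1}$ on $\Sbb$~\cite{Dra}. By minimality, $\prod_{j\ne i}|y-x_j|/|x_i-x_j|\le1$ for all $y\in S_R$. Lagrange interpolation in a stereographic coordinate, applied to the polynomial with an $(N-1)$-fold zero at $-y$, then gives
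\[
1\le\sum_i\bigl(|x_i+y|/2R\bigr)^{N-1}\le\sum_ie^{-c|x_i-y|^2}.
\]
Together with separation, this bounds $\dist(y,X)$.

The potential of the points other than $x_i$ is minimal at $x_i$. Subtract from it this minimum, the boundedly many logarithms of points near $x_i$, and a bounded smooth local potential of the background. What remains is harmonic on $B(x_i,C)$ and bounded at $x_i$. It is bounded below away from the other points, hence near them too by the minimum principle. Harnack's inequality bounds its gradient on $B(x_i,C/2)$, and these discs cover $S_R$. \qed

\subsection{Proof of Lemma~\ref{l:local}}

Call a triangle $T$ with vertices in $X$ \emph{good} if it is within $c$ of a lattice triangle and $D_0\le c^2$ at its center. Good triangles do not overlap. By~\eqref{e:chain}, $\int_{B(x,C)}D_0\gtrsim1$ whenever $x$ is not interior to their union.

Fit a lattice to the vertices of a good $T$, and let $F_T=\nabla U$ be its field. At each point of $T$, the misfit of the vertices is $O(\sqrt{D_0})$ and $\sup_T|F-F_T|\lesssim\sqrt D$. We compute in the plane; curvature adds relative errors $O(R^{-2})$. Integration by parts gives
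\[
\frac1\pi\int_Te=\int_T|F-F_T|^2+2\int_{\partial T}UF\cdot n+\Phi,\qquad\Phi=-\int_T\bigl(2U\dv F+|\nabla U|^2+c_0\bigr).
\]
Here $\Phi$ is a smooth function of the three vertices. It vanishes at the lattice triangle and is invariant under that triangle's six symmetries. The only invariant linear form in the displacements is a multiple of the change in area. Hence $\Phi=p(|T|-\frac12)+O(D_0)$ for a constant $p$. The angles of $T$ sum to $\pi$, so $T$ contains half a bump in total, and
\begin{equation}\label{e:gauss}
|T|-\tfrac12=-\int_{\partial T}F\cdot n .
\end{equation}
The sides of a lattice triangle are mirror lines of $\Lambda$, so $F\cdot n=O(\sqrt D)$ on $\partial T$. We may therefore replace $U$ on each side by its standard profile $\bar U$ along a lattice bond. This gives
\begin{equation}\label{e:tri}
\frac1\pi\int_Te=\int_T|F-F_T|^2+\int_{\partial T}(2\bar U-p)F\cdot n+O\bigl(\sqrt{D_0D}\bigr).
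\end{equation}
The boundary terms are $O(\sqrt D)$ and cancel between adjacent good triangles. By threefold symmetry, the first moment of $e$ about the center of $T$ is also $O(\sqrt D)$. Expand $w$ to first order on each good triangle and sum. Elsewhere use $|e|\lesssim1+D$. \qed

\subsection{Proof of Proposition~\ref{p:pos}}

Call a quantity \emph{negligible} if it is $o(M+R)$. Both $N/t^2$ and $R\sqrt M/t$ are negligible. We may pass to subsequences. By Lemma~\ref{l:local}, $|\int e|\lesssim M+1$. Replacing $w$ by $w+\eps$, we may thus assume that $w=\chi^2$, where $\chi\ge0$ obeys the same derivative bounds. Write $\chi_i=\chi(x_i)$, $r_{ij}=|x_i-x_j|$ and $\nu=\dv F$. For a radial Schwartz function $k$, put
\[
\Theta(k)=\sum_{x\in\Lambda}k(x),\qquad Q(k)=\sum_{i,j}\chi_i\chi_jk(r_{ij})-\Theta(k)\sum_i\chi_i^2 .
\]

\emph{Step 1: two cancellations.} Let $Y$ be $F$ or $(\kappa*\nu)F$, where $\kappa$ is an integrable, rapidly decaying radial kernel. For a perfect lattice, $Y$ integrates to zero over each triangle, by threefold symmetry. Sum over good triangles, using~\eqref{e:chain} on dyadic scales and the Cauchy--Schwarz inequality. This gives
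\begin{equation}\label{e:avg}
\int\nabla(\chi^2)\cdot Y=O(R\sqrt M/t+N/t^2).
\end{equation}
Taking $Y=F$ shows that $\sum\chi_i^2-\int\chi^2$ is negligible.

Next, there is a Schwartz seminorm $\|\cdot\|$ such that
\begin{equation}\label{e:stat}
|Q(k)|\le\|k\|(M+R).
\end{equation}
By a dyadic decomposition, it suffices to get the bound $O(L^C(M+R))$ when $k$ is supported in radius $L$ and $\|k\|_{C^2}\le1$. This is trivial for $L\ge R^c$. Otherwise, as $2\chi_i\chi_j=\chi_i^2+\chi_j^2-(\chi_i-\chi_j)^2$, we may replace $Q(k)$ by $\sum_i\chi_i^2(\sum_jk(r_{ij})-\Theta(k))$. By~\eqref{e:chain}, all but $O(L^CM)$ sites have a $CL$-neighborhood close to a lattice. Expand the term of each such site in the displacements. The quadratic errors sum to $O(L^C(M+1))$.

A triangulated patch is infinitesimally rigid, so the linear term can be written in terms of the extensions of nearby nearest-neighbor bonds, with coefficients $O(L^C)$. Average this expression over the symmetries fixing the site, sum over sites, and move each weight $\chi_i^2$ to the bond at a total cost $O(L^CR\sqrt M/t)$. All bonds of $\Lambda$ are equivalent, so all but $O(L^CM)$ bonds receive the same coefficient. The area of a triangle changes, to first order, by a multiple of the sum of the extensions of its sides. We are thus left with a multiple of $\sum_T\chi^2(T)(|T|-\frac12)$ over good triangles. By~\eqref{e:gauss} and summation by parts, this is $O(M+R)$, proving~\eqref{e:stat}.

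By~\eqref{e:stat}, along a subsequence $Q/(M+R)$ converges to a continuous linear functional $I$ on radial Schwartz functions.

\emph{Step 2: $I$ is nonnegative on Gaussians.} By separation, $I(k)$ depends only on the values of $k$ for $r\ge\frac12$. Clearly $I(k)\ge0$ if $k\ge0$ there and $k=0$ on $\Lambda\setminus\{0\}$. We claim that also
\begin{equation}\label{e:pd}
I(k)\ge0\quad\text{if $\widehat k\ge0$ and $\widehat k=0$ on $\Lambda^*\setminus\{0\}$.}
\end{equation}
Hilb's formula gives $P_n(\cos\theta)=J_0((n+\frac12)\theta)+O(\theta^2)$ uniformly in $n$~\cite[Theorem~8.21.6]{Sz}. So the kernel $k(|x-y|)$ acts on harmonics of degree $n$ with eigenvalue
\begin{equation}\label{e:eig}
\widehat k(\xi_n)+O(R^{-2}),\qquad\xi_n=(n+\tfrac12)/(2\pi R).
\end{equation}
This remains true if $k$ has a logarithmic singularity at $0$. On radial Schwartz kernels, the spherical and planar Laplacians differ by $R^{-2}$ times a Schwartz kernel. Applying~\eqref{e:eig} to $(1-\Delta)^2k$, we find $k\ge-O(R^{-2})(1-\Delta)^{-2}$ as operators when $\widehat k\ge0$. The measure $\chi(\sum\delta_{x_i}-1)$ has squared $H^{-2}$ norm $O(N)$, so its $k$-energy is at least $-O(1)$. That energy is $Q(k)$ up to negligible terms, because $\Theta(k)=\widehat k(0)$ by Poisson summation. This proves~\eqref{e:pd}. Writing $k_\alpha=f_\alpha+(k_\alpha-f_\alpha)$ with Theorem~\ref{t:oa}, we get $I(k_\alpha)\ge0$ for every $\alpha$.

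\emph{Step 3: proof of (i).} Fix a radial cutoff $0\le\zeta\le1$, equal to $1$ near $0$ and supported in $|\xi|\le1$. For $\alpha_0>0$ put
\[
G=e^{-\pi|\xi|^2/\alpha_0},\qquad\widehat\kappa=\frac{1-\zeta G}{2\pi|\xi|^2},\qquad k=\phi*\phi*\kappa .
\]
The kernel $\kappa$ decays rapidly, and $k$ is a Schwartz function. Let $\nu_\chi=\dv(\chi F)=\chi\nu+\nabla\chi\cdot F$. Since $n(n+1)/R^2\le4\pi^2\xi_n^2$, \eqref{e:eig} gives
\[
2\pi\int\chi^2|F|^2\ge2\pi\langle\nu_\chi,(-\Delta)^{-1}\nu_\chi\rangle\ge\langle\nu_\chi,\kappa*\nu_\chi\rangle-O(1).
\]
By~\eqref{e:avg}, we may replace $\nu_\chi$ by $\chi\nu$ on the right. In the interaction of two bumps, the first-order terms in $\nabla\chi$ cancel by symmetry about the midpoint. Up to negligible terms, the right side is therefore $\sum\chi_i\chi_jk(r_{ij})-\widehat k(0)\sum\chi_i^2$. As $\zeta$ vanishes on $\Lambda^*\setminus\{0\}$, Parseval and Poisson give $2\pi c_0=\Theta(k)-\widehat k(0)$. Hence $\liminf2\int\chi^2e/(M+R)\ge I(k)$.

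Divide the identity
\[
\widehat\phi^2(1-\zeta G)=(1-G)+(1-\zeta)G+(1-\widehat\phi^2)\zeta G-(1-\widehat\phi^2)
\]
by $2\pi|\xi|^2$. This splits $k$ into four parts. The first is $\int_{\alpha_0}^\infty k_\alpha\,d\alpha/2\alpha$, and this integral converges in the Schwartz topology away from the origin. The second tends to $0$ in that topology as $\alpha_0\to0$. The third satisfies~\eqref{e:pd}. The fourth vanishes for $r\ge1/50$, by Newton's theorem. Letting $\alpha_0\to0$, we obtain
\begin{equation}\label{e:mix}
\liminf\frac{2\int\chi^2e}{M+R}\ge\int_0^\infty I(k_\alpha)\frac{d\alpha}{2\alpha}\ge0 .
\end{equation}

\emph{Step 4: proof of (ii).} Take $\chi=1$, and suppose that $R=O(M)$ and $\int e\le o(M)$. By~\eqref{e:mix} and continuity, $I(k_\alpha)=0$ for all $\alpha$. Put $M_0=\int D_0$. The difference between $F$ and the field of a nearby lattice is curl-free, with divergence bounded by the misfit of the points. Interior estimates, followed by~\eqref{e:tri} and the bound on $F$, give
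\[
M\lesssim1+M_0+\sum_T\int_T|F-F_T|^2\lesssim1+\sqrt{M_0M}+o(M).
\]
So $M\lesssim M_0$. We now contradict $I(k_\alpha)=0$ for large $\alpha$, by a steep-potential argument in the spirit of~\cite{Th}.

Let $g=k_\alpha$ and $P=-g'(a)=2\pi\alpha a\,g(a)$. Let $g_1$ be $g$ cut off smoothly between $r=1.2a$ and $r=1.3a$, so that $\|g-g_1\|=o(P)$ as $\alpha\to\infty$. The Voronoi cells $V_i$ have total area $N$. With $\beta=a/2\sqrt3$, it follows that
\[
Q(g_1)=\sum_i\Bigl[\sum_{j\ne i}g_1(r_{ij})-6g(a)+\frac P\beta(|V_i|-1)\Bigr].
\]
Call $x_i$ \emph{regular} if exactly six other points lie within $1.5a$ of it, and they are $\eps$-close to the vertices of a regular hexagon of radius $a$ around $x_i$. In that case, summing over the six neighbors,
\[
|V_i|-1\ge\beta\sum_j(r_{ij}-a)-C\sum_j(r_{ij}-a)^2-O(R^{-2}),
\]
because at $r_{ij}=a$ the area has a nondegenerate minimum in the angles. For large $\alpha$, the quantity $g(r)-g(a)+P(r-a)$ is at least $c\alpha P(r-a)^2$ on $[\frac12,a]$ and at least $cP(r-a)^2/\eps$ on $[a,a+\eps]$. Fix $\eps$ small. Then the bracket of a regular site is at least $P\sum_j(r_{ij}-a)^2-O(PR^{-2})$, with a further $c\alpha P(a-r_{ij})^2$ for each compressed bond.

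Every Voronoi cell of an $a$-separated planar set has area at least $1$, with equality only for the regular hexagon~\cite{FT}. By compactness, there is $\eps'>0$ such that each irregular site either has $|V_i|\ge1+\eps'$ or lies within distance $C$ of a pair with $r_{jk}\le a-\eps'$. In the first case, its bracket is at least $P\eps'/2\beta$ for large $\alpha$. In the second, the pair supplies $c\alpha P\eps'^2$, which exceeds the $O(P)$ deficits of all nearby sites. Therefore
\[
Q(g_1)\ge cP\Bigl(\#\{\text{irregular sites}\}+\sum_{i\text{ regular}}\sum_j(r_{ij}-a)^2-C\Bigr)\ge c'P(M_0-C),
\]
with constants independent of $\alpha$. The last step holds because the covering radius is bounded and bond lengths determine a patch of regular sites in a Lipschitz way. With~\eqref{e:stat}, this gives $I(k_\alpha)\ge c''P-o(P)>0$, a contradiction. \qed

\subsection{Proof of Proposition~\ref{p:rs}}

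We use the rigidity estimate of M\"uller, Scardia, and Zeppieri~\cite{MSZ}, whose curl-free case is that of~\cite{FJM}. On a bounded simply connected planar Lipschitz domain, each $L^2$ matrix field $\beta$ admits a rotation $O$ with
\begin{equation}\label{e:rig}
\|\beta-O\|_{2}\le C\bigl(\|\dist(\beta,SO(2))\|_{2}+\|\operatorname{curl}\beta\|_{\rm TV}\bigr).
\end{equation}
The constant is invariant under dilation of the domain.

\emph{Nets.} We organize the scales by nested nets, combining the ball construction of~\cite{Je,Sa} with the counting behind well-separated pair decompositions~\cite{CK}. Given a finite $1$-separated set $P=P_0$, let $P_k$ be a maximal $2^k$-separated subset of $P_{k-1}$. Each point of $P$ is within $2^{k+1}$ of $P_k$. For $p\in P_k$ and $k\ge1$, the \emph{ring} $(p,k)$ is $\{8\cdot2^k\le|x-p|<16\cdot2^k\}$. It is \emph{lonely} if no other point of $P_{k-1}$ is within $100\cdot2^k$ of $p$, and \emph{crowded} otherwise.

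For a lonely ring, all points of $P$ within $99\cdot2^k$ of $p$ are within $2^k$ of $p$. So $7\cdot2^k\le\dist(\cdot,P)\le16\cdot2^k$ on it, and it follows that lonely rings are pairwise disjoint. A crowded ring can be charged to a point of $P_{k-1}\setminus P_{k+7}$ within $100\cdot2^k$ of $p$, and each point is charged $O(1)$ times. Hence there are $O(|P|)$ crowded rings in all.

\emph{Step 1: few defects.} We claim that if a disc $B'$ has radius $r\ge e^{CK}$ and $\int_{2B'}D\le K^2$, then $\osc(B')\lesssim K$.

Map the good triangles affinely onto triangles of $\Lambda$. This defines a map $u$ locally, up to orientation-preserving symmetries of $\Lambda$, outside the unit neighborhood of a $1$-separated set $S$ with $|S|\lesssim K^2$. Its \emph{strain energy} $\int\dist^2(\nabla u,SO(2))$ is $O(K^2)$. The gradient $\nabla u$ determines $A$ up to $O(\sqrt D)$.

Suppose $u$ is defined on a ring $(p,k)$ and has strain energy $W\le c4^k$ there. Apply~\eqref{e:rig} and Poincar\'e's inequality to overlapping sectors. They show that $u$ is close to a rigid motion $u_0$, and that its holonomy is a translation $b\in\Lambda$ with $|b|\lesssim\sqrt W$. Thus $b=0$ if $W\le c$, and $|b|\lesssim W$ always. Write $u=u_0+v+b\arg(x-p)/2\pi$ with $v$ single-valued. We \emph{fill} the ring and its interior with
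\[
\beta=\nabla u_0+\nabla(\zeta v)+\zeta\,b\otimes\nabla\arg(x-p)/2\pi ,
\]
where $\zeta$ rises radially from $0$ to $1$ across the ring. This field has strain energy $O(W)$ and curl of mass $|b|$. If $b=0$, it is the gradient of an extension of $u$.

Let $n=\lceil C'K\rceil$ with $C'$ large. We make two rounds of filling. In each we discard a margin along $\partial(2B')$ that is much thinner than $r$. First use the nets of $S$. Among $n$ consecutive levels starting from $10$, there is one at which both the number of crowded rings and the strain energy of the lonely rings are $O(K^2/n)$. Fill its lonely rings with $W\le c$. The remaining defects lie within $2^{n+12}$ of a set $S'$ of $O(K^2/n)$ points.

Now use the nets of $S'$, at the $n$ levels starting from $n+20$. There are $O(K^2/n)\le n/2$ crowded rings in all, so half of these levels have none. At one such level the rings have total strain energy $O(K^2/n)\lesssim K$. Fill them all. The field $\beta$ is now defined throughout $B'$, and we can choose a single branch because $B'$ is simply connected. It has strain energy $O(K^2)$ and curl $O(K)$, so~\eqref{e:rig} gives $\|\beta-O\|_2\lesssim K$. The filled area is $O(K^216^n)\le r$. This proves the claim.

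\emph{Step 2: many defects.} Let $P$ consist of the centers of the minimal dyadic squares of side at least $1$ on which $D1_{10B}$ has integral at least $cK^2$. Add the center of $B$ unless it is within $1$ of these. Then $|P|\lesssim1+M_B/K^2$. Put $d=\dist(\cdot,P)$ and $r_0=12e^{CK}$. Wherever $d(x)\ge r_0/3$ in $6B$, the disc $B(x,d/2)$ is covered by boundedly many dyadic squares that miss $P$. So Step~1 applies to $B(x,d/4)$. Let $\bar A(x)$ be a smooth average of $A$ over $B(x,d(x)/8)$. Then
\[
|\nabla\bar A|\lesssim K/d^2\ \text{ where }d\ge r_0/3,\qquad\int_{B\cap\{d\ge r_0\}}|A-\bar A|\lesssim K\int_B\frac1d\lesssim K\ell|P| .
\]
Each $x\in B$ with $d(x)\ge r_0$ lies in a ring $(p,k)$ with $7\cdot2^k\le d(x)<16\cdot2^k$: take the least $k$ for which $\dist(x,P_k)<16\cdot2^k$. The points whose ring is crowded contribute $O(K|P|)$ to $\int|\nabla\bar A|$.

Consider the lonely rings that meet $B$ and have $16\cdot2^k>r_0$. Group them into maximal annuli with a common center and consecutive levels. Two such annuli with the same center are separated by a crowded ring, so there are $O(|P|)$ of them. On each, $\bar A$ differs from a constant by $O(K/|x-p|)$. Replace it by that constant. Each replacement costs $O(K\ell)$ in $L^1$ and creates jumps of total mass $O(K)$. The resulting bounded function has variation $O(K|P|)$ in $B\setminus Z$, where $Z=\{d\le r_0\}$ has perimeter $O(r_0|P|)$.

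Let $f$ be its real or imaginary part, minus a median. For $y>0$, the relative isoperimetric inequality, applied to $\{f>y\}\setminus Z$, gives
\[
|\{f>y\}|\lesssim\ell\operatorname{Per}(\{f>y\};B\setminus Z)+(r_0|P|)^2 ,
\]
and likewise for $-f$. Integrating in $y$ with the coarea formula, we get $\osc(B)\lesssim K|P|+(r_0|P|)^2/\ell$. \qed

\subsection{Proof of Lemma~\ref{l:limit}}

The measures $t_jD_j(t_j\cdot)$ are bounded, so a subsequence converges. The statements about $\lambda$ follow from Lemma~\ref{l:local} and the Arzel\`a--Ascoli theorem. Apply Proposition~\ref{p:rs} to a disc of radius $rt_j$, let $j\to\infty$, and optimize $K$; when $m(B_{11r})\gtrsim r$, use the trivial bound $\osc\lesssim r$. For the rescaled orientations this gives
\begin{equation}\label{e:osc}
\limsup_j\osc(B_r)\lesssim\frac{m(B_{11r})}{\log\bigl(2+r/m(B_{11r})\bigr)} .
\end{equation}
So they are locally within $O(r)$ in $L^1$ of functions that are constant on a grid of mesh $r$. This gives compactness. The limit $A$ satisfies~\eqref{e:osc}, and mollification shows that $|\nabla A|\lesssim m$.

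We now use standard facts on $BV$ functions and densities~\cite[Chapters~2--3]{AFP}. The diffuse part of $\nabla A$ vanishes on sets of $\sigma$-finite length. Hence at almost every point for that part, three things hold: $m(B_r)=o(r)$; the point is an $m$-Lebesgue point of $d\nabla A/dm$ with nonzero value; and $m(B_{11r})\lesssim m(B_{r/2})$ along some sequence $r\to0$. Testing $\nabla A$ against a bump on $B_r$ gives $m(B_{r/2})=O(\osc(B_r))=o(m(B_{11r}))$, a contradiction. So the diffuse part is zero.

At $\Hh$-almost every point of the rectifiable set $J_A$, the blow-ups of $A$ converge to a step function, and those of $m$ and $\lambda$ converge to $\mu$ and $s$ times length on the tangent line. By a diagonal argument, this is a wall limit, so $\max(s,0)\ge\sigma(A^+,A^-)$. Also~\eqref{e:osc} gives $|A^+-A^-|\lesssim\mu/\log(2+1/\mu)$, whence $\mu\gtrsim\psi(|A^+-A^-|)$. \qed

\subsection{Proof of Proposition~\ref{p:lower}}

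Take minimizers along a sequence that realizes $\underline c$. Proposition~\ref{p:upper}, for a plan without walls, gives $\int e\le CR$. Hence $M=O(R)$ by Proposition~\ref{p:pos}(ii). Constants below may depend on this sequence.

\emph{Step 1: gluing.} Let $t=R^{3/5}$, and let $\{z_i\}$ be a maximal $t$-separated subset of $S_R$. It has $O(R^{4/5})$ points. Put $B_i=B(z_i,3t)$ and $M_i=\int_{B(z_i,100t)}D$, so that $\sum M_i\lesssim M$. Choose independent radii $r_i\in(t,2t)$ with a fixed smooth density at scale $t$, and set $V_i=B(z_i,r_i)\setminus\bigcup_{j<i}B(z_j,r_j)$. The functions $p_i(x)=\Pr(x\in V_i)$ form a partition of unity with $|\nabla^kp_i|\lesssim t^{-k}$ for $k\le2$.

Given $BV$ orientation fields $A^i$ on the $B_i$, let $\hat A=A^i$ on $V_i$. The expected mass of the jumps of $\hat A$ along the cuts is at most
\begin{equation}\label{e:glue}
C\sum_it^{-1}\int_{B_i}|A-A^i| .
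\end{equation}

\emph{Step 2: $\underline c>0$.} Flatten each patch and use Proposition~\ref{p:rs} with $K=1$, or the trivial bound if $M_i>t$. This gives radial fields $A^i$ for which the $i$-th term of~\eqref{e:glue} is $O(1+M_i)$. Their derivatives have total mass $O(t)$. After scaling to $\Sbb$, some $\hat A$ therefore has total variation $\lesssim M/R+o(1)$. But the variation of a unit orientation field on $\Sbb$ is bounded below. Otherwise $BV$ compactness would produce a parallel one, which curvature forbids. So $M\gtrsim R$, and Proposition~\ref{p:pos}(ii) gives $\underline c>0$.

\emph{Step 3: a polycrystal close to the minimizer.} Fix $K$ large, then $\eta$ with $e^{CK}\eta\le1/K$, and put $\eps'=\eta/K$. If $M_i<\eta t$, Proposition~\ref{p:rs} gives a radial field $A^i$ whose term in~\eqref{e:glue} is $O(K+M_i/K)$. If $M_i>t/\eta$, any radial field gives a term $O(t)\lesssim\eta M_i$. Call the other indices \emph{active}. There are $O(R/\eta t)$ of them.

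Flatten the active patches and rescale them by $t$. The limits of sequences of such patches form a compact set, by Lemma~\ref{l:limit} and a diagonal argument. For each limit $(A',m',\lambda')$, fix a smooth $0\le w'\le1$ such that $w'\lambda'$ is within $\eps'$ of the positive part $\lambda'_+$ in total variation on $B(0,3)$. Consider the open neighborhood of this limit in which
\begin{itemize}[nosep]
\item the orientation is within $\eps'$ of $A'$ in $L^1(B(0,4))$;
\item the defect in $B(0,4)$ exceeds $m'(B(0,3))-\eps'$;
\item $w'$ times the energy density is within $\eps'$ of $w'\lambda'$ in the dual of $C^2_c(B(0,4))$.
\end{itemize}
Finitely many of these neighborhoods cover the set of limits. For large $N$ they also contain every active patch. Assign to each active $i$ a corresponding $(A^i,m^i,\lambda^i)$ and $w_i$. Transplant $A^i$ to $B_i$ by stereographic projection, which preserves angles exactly and differs from Lambert's chart by $o(1)$.

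The sum~\eqref{e:glue} is now $O(R/K)$, and the diffuse part of $\nabla\hat A$ has mass $O(t)$. Let $W$ be the union of the sets $J_{A^i}\cap\operatorname{int}V_i$ over active $i$. By Lemma~\ref{l:limit}, $\int_W\psi(|\hat A^+-\hat A^-|)\lesssim R$. The same lemma gives a Borel density $s\ge\sigma$ on $W$, whose expected integral is at most
\[
(1+o(1))\,t\sum_{i\text{ active}}\int p_i\,d\lambda^i_+\le\int\Bigl(\sum_{i\text{ active}}p_iw_i\Bigr)e+O(R/K)\le\int e+O(R/K).
\]
The last step is Proposition~\ref{p:pos}(i) for the weight $1-\sum p_iw_i$. It applies because the $w_i$ come from a finite list.

Scale to $\Sbb$, and choose radii for which $\int_Ws+\sqrt K\,|\nabla\hat A|(\Sbb\setminus W)$ is at most its mean. For one large $N$ we obtain
\begin{equation}\label{e:poly}
\int_Ws\le\underline c+CK^{-1/2},\qquad|\nabla\hat A|(\Sbb\setminus W)\lesssim K^{-1/2},\qquad\int_W\psi(|\hat A^+-\hat A^-|)\lesssim1 ,
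\end{equation}
with constants independent of $K$.

\emph{Step 4: discarding weak walls.} Let $v_k$ be the mass of the jumps of $\hat A$ on $W$ that are smaller than $2^{-k}$. The logarithm in $\psi$ gives $\sum_{k\ge1}v_k\lesssim1$. Given $\eps>0$, choose $k_1<k_2$ such that $k2^{-k}\le\eps$ for $k\ge k_1$ and $\sum_{k=k_1}^{k_2}1/k\ge1/\eps$. Take $K\ge(k_2/\eps)^2$ in Step~3. Some $k\in[k_1,k_2]$ has $kv_k\lesssim\eps$. Let $W'$ be the part of $W$ where the jump is at least $2^{-k}$. Then
\[
\Hh(W')\lesssim2^k,\qquad k\,|\nabla\hat A|(\Sbb\setminus W')\lesssim\eps .
\]

\emph{Step 5: straightening.} At almost every $x\in W'$ there are arbitrarily small radii $r$ with the following properties. The set $W'\cap B(x,r)$ has length $2r+o(r)$, and the integral of $s$ over it is $2rs(x)+o(r)$. On $\partial B(x,r)$, the field $\hat A$ is within $o(r)$ in $L^1$ of the step field obtained by transporting $\hat A^\pm(x)$ along, and then away from, the diameter tangent to $W'$. By the Vitali--Besicovitch theorem, finitely many disjoint closed discs of this kind cover all but an arbitrarily short part of $W'$. Replace $\hat A$ by the step field in each disc, and take the diameters as walls. Up to arbitrarily small errors, the walls have total length $\Hh(W')$ and cost at most $\int_Ws$, and the variation off the walls is at most $|\nabla\hat A|(\Sbb\setminus W')$.

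Finally, take cells of a very high level. Keep the field on cells that meet a wall and lie in its disc. On every other cell, replace it by the closest radial field. By Poincar\'e's inequality on adjacent cells, the variation off the walls grows by at most an absolute factor, plus an arbitrarily small amount. Triangulate, and trim the walls slightly near their ends and near the vertices. The result is a plan with $\len\lesssim2^k$ and $k\var\lesssim\eps$. With $\delta=4^{-k}$, \eqref{e:cost} and~\eqref{e:poly} give $\cost(\Pl,\delta)\le\underline c+O(\eps)$. \qed

\end{document}
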